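# The triangulation conjecture and the Hauptvermutung for differences of convex functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Triangulation Conjecture and the Hauptvermutung both become true, in every dimension, when the coordinates of the homeomorphisms involved are locally differences of convex functions (DC). For example, every DC manifold is DC homeomorphic to exactly one PL manifold. This determines the place of Perelman's DC structures among the classical structures on manifolds. In contrast, every closed topological manifold $M^n$ with $n\ge5$ has an atlas whose transition maps are differentiable at every point.

## 1 Introduction

The Triangulation Conjecture predicted that every manifold is homeomorphic to a polyhedron, and the Hauptvermutung that homeomorphic polyhedra are PL homeomorphic. Milnor [Mi] disproved the second statement. For closed $M^n$ with $n\ge5$, Kirby and Siebenmann [KS] identified the obstruction $KS(M)\in H^4(M;Z/2)$ to a combinatorial triangulation. By Galewski–Stern [GS] and Matumoto [Mat], a simplicial triangulation exists exactly when
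$$\delta_\alpha KS(M)=0,\tag{1.1}$$
where $\delta_\alpha$ is the Bockstein determined by the Rochlin homomorphism. Randall [Ra] gave eight equivalent forms of the assertion that (1.1) always holds, and Manolescu [Man] refuted that assertion.

We ask how much regularity restores the two conjectures. A $C^1$ atlas is enough by Cairns [Ca] and Whitehead [Wh]. Subanalytic homeomorphisms are enough by Shiota and Yokoi [SY]. A Lipschitz atlas is not, since Sullivan [Su] proved that every manifold of dimension $n\ne4$ has one. In dimension 4 there are gauge-theoretic restrictions on Lipschitz structures [DS].

A map is *DC* if its coordinates are locally differences of convex functions. A *DC homeomorphism* is DC in both directions, and a *DC manifold* is a manifold with an atlas whose transition maps are DC. Perelman [Pe] introduced these structures because the regular part of an Alexandrov space carries one. PL manifolds and smooth manifolds are DC, and DC manifolds are Lipschitz. Kapovitch [Ka, section 1] raised the problem of relating DC structures to the classical ones, and remarked that nothing beyond such inclusions was known. We know of no later solution. We solve the problem by proving the following statements.

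**(1.2)** *Every DC manifold is DC homeomorphic to a combinatorial manifold.*

**(1.3)** *Every DC homeomorphism between polyhedra can be approximated by PL homeomorphisms.*

Dimension 4 is included, and the polyhedra in (1.3) need not be manifolds.

A DC map can fail to be differentiable on a dense set, and every closed set is the zero set of a DC function. So the usual arguments by linear approximation or stratification do not apply. We instead cover the space by balls of widely different sizes, each centered at a point where the convex functions involved are almost homogeneous. The balls determine a Voronoi decomposition whose faces turn out to be cones.

Three ingredients are borrowed. Triangulation by the nerve of a Voronoi decomposition comes from Edelsbrunner and Shah [ES]. The use of weights to avoid degeneracy comes from [CDE]. The principle that a cone with two vertices splits off a line is used much as in Cheeger and Naber [CN].

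We construct the triangulations and prove (1.3) in section 2. In section 3 we deduce (1.2), list some conditions equivalent to triangulability, and show that differentiability at every point is not among them.

## 2 DC Triangulations

Polyhedra are locally compact subsets of Euclidean spaces, as in [RS]. Open subsets of polyhedra are polyhedra, and every polyhedron is PL homeomorphic to a closed one. A map on a subset of $R^M$ is DC if it extends near each point to a DC map on an open set.

PL maps and $C^2$ maps are DC. DC maps are locally Lipschitz, and they have one-sided directional derivatives $f'(z;\xi)$ which obey the chain rule. We use three known facts.

- **(H)** Composites of DC maps are DC. A DC function on $R^M$ is a difference of two convex functions on $R^M$ [Ha].
- **(M)** A continuous map on an open set is DC if it agrees at each point with one of finitely many DC maps [VZ, Lemma 4.8].
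- **(I)** The inverse of a bi-Lipschitz DC map between open subsets of $R^M$ is DC [VZ, Theorem 5.2].

A pair is a *DC cone* if it is DC homeomorphic to $(c\Lambda,\Lambda)$, where $c\Lambda$ is the cone on a compact polyhedron $\Lambda$. PL cones are defined likewise. The cone on the empty set is a point. Homogeneous means positively homogeneous of degree one.

**Lemma 2.1**

1. *A map on a polyhedron is DC if it is DC on each member of a locally finite closed cover.*
2. *A homogeneous map on a polyhedral cone is DC if it is DC away from the vertex. In particular, the cone on a DC homeomorphism of compact polyhedra is a DC homeomorphism.*
3. *Let convex functions $u_i$ converge to $u$ locally uniformly on $R^M$, and let $z_i\to z$ and $\xi_i\to\xi$. If $u'(z;-\xi)=-u'(z;\xi)$, then $u_i'(z_i;\xi_i)\to u'(z;\xi)$.*

**Proof of 2.1** (1) Near a given point, let $f_1,\dots,f_m$ be DC extensions of the pieces of the map $f$. Let $\pi$ be a PL retraction of a neighborhood onto the polyhedron. Then $f\pi$ is continuous and agrees at each point with some $f_j\pi$, so (M) applies.

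(2) Cover the cone by the cones over finitely many small simplices, each lying in a hyperplane which misses the origin. On such a simplex every coordinate is a difference of Lipschitz convex functions. Each of these is the restriction of the supremum of a bounded family of linear functions, and that supremum is convex and homogeneous on $R^M$. Thus the map is DC on each simplicial cone, and (1) applies.

(3) For $t>0$, convexity gives
$$\frac{u_i(z_i)-u_i(z_i-t\xi_i)}{t}\le u_i'(z_i;\xi_i)\le\frac{u_i(z_i+t\xi_i)-u_i(z_i)}{t}.$$
Let $i\to\infty$ and then $t\to0$. ∎

We next put spheres in general position. Let $r_l=1/l!$, so that $r_l/r_k\le 1/l$ for $k<l$. A *ball* $b$ has a center $p_b\in R^N$, a level $l_b$, a scale $r_b=r_{l_b}$, and a radius $\rho_b=w_br_b$ with $2\le w_b\le2.1$. Put
$$\phi_b(x)=|x-p_b|^2-\rho_b^2 .$$
Let $S_b$ be the sphere with the same center and radius in $R^{N+1}\supset R^N$. A ball $a\neq b$ is a *neighbor* of $b$ if $l_a\le l_b$ and $S_a$ passes within $5r_b$ of $p_b$.

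Suppose constants $0<\tau_m\le1$ are given. A set of $m$ balls with smallest scale $r$ is *transverse* if, at each $x\in R^{N+1}$ within $\tau_mr$ of all their spheres, the unit vectors $(x-p_b)/|x-p_b|$ have Gram determinant at least $\tau_m$. For $m=N+2$ this means that there is no such $x$.

**Lemma 2.2** *There are constants $\tau_1,\dots,\tau_{N+2}$ and $l_0$, depending only on $N$, with the following property. For each $l\ge l_0$, let a set of centers in $R^N$ with mutual distances at least $r_l$ be given. Then radii can be chosen so that every set of at most $N+2$ balls is transverse, and every ball has at most $\nu=17^N+N+1$ neighbors.*

**Proof of 2.2** Fix a finite set $W\subset[2,2.1]$ with more than $2^{\nu+1}$ elements, and put $\tau_1=1$. Given $\tau_{m-1}$, we claim that some $\tau_m$ has this property: if $B$ is a transverse set of $m-1$ balls, and $b$ has a prescribed center and a prescribed level not less than theirs, then $B\cup\{b\}$ is transverse for all but at most two values $w_b\in W$.

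Otherwise take counterexamples with $\tau_m\to0$, normalized so that $p_b=0$ and $r_b=1$. Along a subsequence the same three values fail, and the spheres of $B$ converge to spheres or hyperplanes. We obtain three points of their intersection with distinct norms. At each of them the $m-1$ normals are independent and the position vector lies in their span. So $|x|$ has three critical values on the intersection. This is impossible, because the intersection is a round sphere or an affine subspace.

Choose $l_0$ with $5/l_0\le\tau_{N+2}$. Select the radii one at a time, level by level. When $b$ is reached, a set $B\cup\{b\}$ imposes a condition only if $B$ consists of neighbors of $b$.

By volume comparison, at most $17^N$ neighbors have level $l_b$. At most $N+1$ have lower level, since $N+2$ of them would violate transversality at $p_b$. Hence at most $2^{\nu+1}$ values of $w_b$ are excluded. ∎

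Now suppose each ball $b$ labels a continuous function $\varphi_b$ on some space. Assume that the sets $\{\varphi_b<0\}$ cover the space and that the sets $\{\varphi_b\le0\}$ form a locally finite family. Define
$$V_b=\{\varphi_b\le0,\quad \varphi_b\le\varphi_a\text{ for }l_a=l_b,\quad \varphi_a\ge0\text{ for }l_a<l_b\}.$$
These sets cover the space: at a given point, take the lowest level at which some $\varphi_b$ is negative, and minimize over that level. For a nonempty finite set $J$ of balls put
$$F_J=\bigcap_{b\in J}V_b,\qquad \partial F_J=\bigcup_{J'\supsetneq J}F_{J'}.$$

Choose $b\in J$ of highest level. Put $h_b=-\varphi_b$. For $a\ne b$, put $h_a=\varphi_a-\varphi_b$ if $l_a=l_b$, and $h_a=\varphi_a$ if $l_a<l_b$. Then $V_b$ is the set where all these functions are nonnegative. For $a\neq b$ with $l_a\le l_b$, a point of $V_b$ lies in $V_a$ exactly when $h_a=0$. It lies in some $V_a$ of higher level exactly when $h_b=0$. Consequently:

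**(2.3)** *$F_J$ is given by the equations $h_a=0$ for $a\in J-\{b\}$ and the inequalities $h_a\ge0$ for all other $a$ with $l_a\le l_b$, including $a=b$. Its subset $\partial F_J$ consists of the points where one of these inequalities is an equality.*

Let $X\subset R^N$ be closed. A *chart* for $X$ consists of a polyhedron $P\subset R^M$, a relatively compact open subset $O$ of $P$, and a map
$$f=(u_1-u_2,\ \dots,\ u_{2N-1}-u_{2N}),\qquad u_j\text{ convex on }R^M,$$
which carries $O$ by a bi-Lipschitz homeomorphism onto an open subset $U$ of $X$.

Let $T_qP$ be the tangent cone of $P$ at $q$. For $q\in O$, we call $f(q)$ *$\eta$-conical at level $l$* if $l\ge1/\eta$ and, for all $|z|\le r_l/\eta$ and all $j$,
$$q+z\in O\iff z\in T_qP,\qquad |u_j(q+z)-u_j(q)-u_j'(q;z)|\le\eta r_l.\tag{2.4}$$
For fixed $\eta$, every point of $U$ is $\eta$-conical at all sufficiently high levels.

The proof of (1.3) requires us to perturb the data. Given convex functions $\tilde u_j$ on $R^M$ and $Q$ on $R^N$, form $\tilde f$ from the $\tilde u_j$ and put
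$$\varphi_a=Q\circ\tilde f-2\langle p_a,\tilde f\rangle+|p_a|^2-\rho_a^2 .\tag{2.5}$$
The *exact* choice $\tilde u_j=u_j$, $Q(x)=|x|^2$ gives $\varphi_a=\phi_a\circ f$.

Write $p_b=f(q_b)$ with $q_b\in O$. We call $(\tilde u,Q)$ an *$\eta$-approximation at $b$* if $|\tilde u_j-u_j|\le\eta r_b$ on the unit ball about $q_b$, and $\bigl|Q(x)-|x|^2\bigr|\le\eta r_b^2$ on the unit ball about $p_b$. Put
$$O_b=\{z\in O:\ |f(z)-p_b|<3r_b\}.$$
Let $J$ consist of $b$ and some of its neighbors. We denote by $(G,\partial G)$ the pair cut out of $O_b$ by (2.3), using only the functions (2.5) of $b$ and its neighbors.

**Proposition 2.6** *Every chart has a constant $\eta>0$ with the following property. Let $b$ belong to a family given by 2.2. Suppose that the centers of $b$ and its neighbors lie in $U$ and are $\eta$-conical at their own levels. Then, for each $J$, one of the following holds.*

- *$G$ is empty for every $\eta$-approximation at $b$.*
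- *$(G,\partial G)$ is a DC cone for every $\eta$-approximation at $b$, and is a PL cone whenever $\tilde u$ and $Q$ are PL.*

**Proof of 2.6** Consider a sequence of such configurations and approximations with $\eta_i\to0$. We pass to subsequences freely and usually omit the index $i$. We will obtain a limit set $G_\infty$ which does not depend on the approximations. It suffices to show that $G$ is eventually empty if $G_\infty$ is empty, and is eventually a cone otherwise.

*Step 1: the limit.* Write $p,q,r$ for $p_b,q_b,r_b$, and let $C$ be the bi-Lipschitz constant of the chart. Only finitely many tangent cones occur on $O$, so we may assume that $T=T_qP$ is fixed. We may also fix the number of neighbors, the subset $J$, and which neighbors have level $l_b$.

The convex functions
$$z\mapsto\bigl(\tilde u_j(q+rz)-u_j(q)\bigr)/r$$
converge locally uniformly to convex functions $u_{j,\infty}$. The limits are the same as for the exact choice, and they are homogeneous by (2.4). Thus
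$$f_i(z)=\bigl(\tilde f(q+rz)-p\bigr)/r$$
converges to a homogeneous map $f_\infty$, which is $C$-bi-Lipschitz on $T$. Similarly, the convex functions
$$Q_i(x)=\bigl(Q(p+rx)-|p|^2-2r\langle p,x\rangle\bigr)/r^2$$
converge to $|x|^2$.

Divide $h_a$ by $rr_a$. In the rescaled variable it becomes $g_{a,i}\circ f_i$, where
$$g_{b,i}=w_b^2-Q_i,\qquad g_{a,i}(x)=2\Bigl\langle\frac{p-p_a}{r_a},x\Bigr\rangle+c_{a,i}+\epsilon_{a,i}Q_i(x)\quad(a\ne b).$$
Here $\epsilon_{a,i}=0$ if $l_a=l_b$, and $\epsilon_{a,i}=r/r_a\le\eta_i$ otherwise. The remaining coefficients are bounded because $a$ is a neighbor. So we may assume convergence to
$$g_b(x)=w^2-|x|^2,\qquad g_a(x)=2\langle n_a,x\rangle+c_a,\qquad n_a=\lim\,(p-p_a)/r_a .$$
Let $G_\infty\subset T$ be defined by (2.3) with the functions $g_a\circ f_\infty$.

The rescaled $O_b$ lies in $T\cap\{|z|<3C\}$. Conversely, for fixed $R$ and large $i$, every $z\in T$ with $|z|\le R$ and $g_{b,i}f_i(z)\ge0$ lies in the rescaled $O_b$. If $G_\infty$ is empty, compactness shows that $G$ is eventually empty. We assume from now on that $G_\infty\ne\emptyset$.

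*Step 2: directions of linearity.* Let $L$ be the set of vectors $v$ such that $T+Rv=T$ and $u_{j,\infty}(v)+u_{j,\infty}(-v)=0$ for all $j$. Homogeneous convex functions are subadditive. Hence $L$ is a linear subspace, and
$$u_{j,\infty}(z+v)=u_{j,\infty}(z)+u_{j,\infty}(v)\qquad(z\in R^M,\ v\in L).$$
In particular $f_\infty$ is linear on $L$.

For a neighbor $a$, put $d=q-q_a$ and $v_a=\lim d/r_a$. We claim that
$$v_a\in L\quad\text{and}\quad f_\infty(v_a)=n_a.\tag{2.7}$$
Near $q$, the polyhedron $P$ agrees with a cone with vertex $q_a$. So $T+Rd=T$, and therefore $T+Rv_a=T$.

Next let $e(t)=u_j(q+td)-u_j(q)$. Condition (2.4) at $q_a$ gives $e(1)+e(-1)\le3\eta_ir_a$. Convexity gives
$$-e(-1)\le e(t)/t\le e(1)\qquad(0<|t|\le1).$$
Take $t=\pm r/r_a$, divide by $r_a$, and pass to the limit. We find
$$u_{j,\infty}(\pm v_a)=\pm\lim\,\bigl(u_j(q)-u_j(q_a)\bigr)/r_a,$$
which proves (2.7).

If $\xi=\lambda z+v$ with $\lambda\in R$ and $v\in L$, then
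$$u_{j,\infty}'(z;\xi)=\lambda u_{j,\infty}(z)+u_{j,\infty}(v),$$
and this changes sign with $\xi$. Apply 2.1(3) to the rescaled $\tilde u_j$ and to $Q_i$. The chain rule yields
$$(g_{a,i}f_i)'(z_i;\xi_i)\to(g_af_\infty)'(z;\xi)\quad\text{if }z_i\to z\text{ and }\xi_i\to\xi\in Rz+L.\tag{2.8}$$

*Step 3: a vertex for the cone.* Take $x\in f_\infty(G_\infty)$ and put $\hat x=(x,\sqrt{g_b(x)})\in R^{N+1}$. This point lies on the limit of the rescaled $S_b$, with normal $\hat x$. It also lies on the limit of $S_a$ for each neighbor with $g_a(x)=0$. The normal there is $\hat x+n_a$ if $l_a=l_b$, and $n_a$ otherwise.

By transversality these normals are independent. So the vectors $n_a$ with $g_a(x)=0$ are independent. If $g_b(x)=0$, they remain independent when $x$ is added. Thus the functions $g_a$, including $g_b$, which vanish at $x$ have independent gradients there.

We can therefore move $x$ in $R^N$ so that the equations of (2.3) still hold and all the inequalities become strict. Project the resulting point orthogonally to the subspace $f_\infty(L)$. By (2.7) this preserves $g_a$ for $a\ne b$, and it does not decrease $g_b$. We obtain $x_0=f_\infty(z_0)$, with $z_0\in L$, at which the equations hold and the inequalities are strict.

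Since $|x_0|<2.1$, every point of the rescaled $G$ is at distance less than $6C$ from $z_0$.

*Step 4: the equations.* Let $H_i$ be the map with coordinates $g_{a,i}f_i$ for $a\in J-\{b\}$, and let $H$ be its limit. Let $L_1\subset L$ be the span of the corresponding $v_a$. Put $E=L_1^\perp$ and $T_1=T\cap E$, so that $T=L_1+T_1$.

For $v\in L_1$ we have $H(z+v)=H(z)+Av$, where $A$ is linear. It is an isomorphism from $L_1$ onto $R^{|J|-1}$ by (2.7) and the independence of the $n_a$. Hence the zero set of $H$ is parametrized by
$$\sigma(y)=z_0+y+\psi(y),\qquad \psi(y)=-A^{-1}H(z_0+y),\qquad y\in E.$$
The map $\psi$ is homogeneous, because $z_0\in L$ and $H(z_0)=0$.

Let $D\subset E$ be the ball of radius $7C$, and let $D'\subset L_1$ be a much larger ball. By (2.8), the Lipschitz constant of
$$v\mapsto v-A^{-1}H_i(z_0+y+v)$$
on $D'$ tends to zero uniformly for $y\in D$. This map converges to the constant $\psi(y)$, so it has a unique fixed point $\psi_i(y)$ for large $i$. The maps $\psi_i$ are uniformly Lipschitz and converge to $\psi$.

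The map $(y,v)\mapsto(y,H_i(z_0+y+v))$ is bi-Lipschitz on $D\times D'$. Thus $\psi_i$ is DC by (I), and it is PL if the data are PL.

Put $\sigma_i(y)=z_0+y+\psi_i(y)$. For each inequality in (2.3) put $k_{a,i}=g_{a,i}f_i\sigma_i$, and let $k_i=\min_a k_{a,i}$. Then $\sigma_i$ identifies the rescaled $(G,\partial G)$ with the pair
$$\bigl(\{k_i\ge0\},\ \{k_i=0\}\bigr)\quad\text{in }T_1\cap\{|y|\le6C\}.\tag{2.9}$$
Its inverse is an affine projection.

*Step 5: the inequalities.* Let $k_a=\lim k_{a,i}$. For a unit vector $\theta\in E$ and $t\ge0$ we have
$$k_a(t\theta)=g_a(x_0+tx_\theta),\qquad x_\theta=f_\infty(\theta+\psi(\theta)).$$
This is concave in $t$. Choose $c>0$ with $k_a(0)\ge3c$ for all the inequalities. Wherever $k_a(t\theta)\le2c$ and $t\le6C$, the derivative in $t$ is then at most $-c/(6C)$.

We claim that the right derivatives of $k_{a,i}(t\theta)$ in $t$ converge to those of $k_a(t\theta)$, uniformly for $t\le 6C$ bounded away from zero. Let $t_i\to t>0$ and $\theta_i\to\theta$. Put
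$$z_i=\sigma_i(t_i\theta_i),\qquad \xi_i=\sigma_i'(t_i\theta_i;\theta_i),\qquad z=\lim z_i=\sigma(t\theta).$$
The vectors $\xi_i$ are bounded. Any limit has the form $\xi=\theta+v$ with $v\in L_1$, so it lies in $Rz+L$. By (2.8),
$$0=H_i'(z_i;\xi_i)\to H'(z;\xi)=A(v-\psi(\theta)).$$
Hence $\xi=\theta+\psi(\theta)$, and a second use of (2.8) proves the claim.

It follows that, for large $i$, the right derivative of $k_i(t\theta)$ is at most $-c/(12C)$ wherever $k_i\le c$. Also $k_i(0)>c$. For $\theta\in T_1$ we have $|x_\theta|\ge1/C$, so $k_i(6C\theta)<0$.

Each ray of $T_1$ therefore meets the first set in (2.9) in a nondegenerate segment starting at $0$. It meets the second set only at the far end of that segment. If the data are PL, (2.9) is a pair of compact polyhedra forming a rectilinear cone, and we are done.

In general, let $t_i(y)$ be the length of the segment in the direction of $y\ne0$. Near these endpoints, the map $(y,t)\mapsto(y,k_i(ty/|y|))$ is locally bi-Lipschitz on $(E-\{0\})\times R$. So $t_i$ is DC by (I). With $\|y\|$ the maximum norm, the map
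$$y\mapsto\frac{t_i(y)\,\|y\|}{|y|}\,y$$
is a DC homeomorphism of $T_1$ by 2.1(2). It carries the polyhedral cone $T_1\cap\{\|y\|\le1\}$ and its base onto (2.9). ∎

A *DC polyhedron* is a closed subset of some $R^N$ in which every point has an open neighborhood DC homeomorphic to a polyhedron.

**Theorem 2.10** *Every DC polyhedron $X$ is DC homeomorphic to a polyhedron.*

**Proof** A convex function defined near a point agrees near that point with a convex function on all of $R^M$. So $X$ has a locally finite family of charts which are DC homeomorphisms onto open sets $U_\beta$. Choose compact sets $X_\beta\subset U_\beta$ covering $X$, and let $\eta_\beta$ be given by 2.6.

Call $p\in X$ *good at level* $l\ge l_0$ if the following holds for each $\beta$ with $\operatorname{dist}(p,X_\beta)\le10r_l$: the set $X\cap B(p,3r_l)$ lies in $U_\beta$, and $p$ is $\eta_\beta$-conical at level $l$ in that chart. Every point is good at all sufficiently high levels.

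We choose centers level by level. At level $l$, consider the good points which lie in no open ball $B(p_a,2r_a)$ of lower level. Take a maximal subset of them with mutual distances at least $r_l$.

The open balls $B(p_a,2r_a)$ cover $X$. Each compact subset of $X$ is covered by finitely many of them, so it contains no centers above a certain level. The family is therefore locally finite. Choose radii by 2.2, and form $V_b$ and $F_J$ from the functions $\phi_b|X$.

Fix $b$ and choose $\beta$ with $p_b\in X_\beta$. Every neighbor satisfies $|p_a-p_b|\le10r_a$, so the hypotheses of 2.6 hold in this chart.

If $a\ne b$ has $l_a\le l_b$ and is not a neighbor, then $\phi_a$ has no zero on the closed ball of radius $3r_b$ about $p_b$. If it is negative there, then $l_a<l_b$ and $V_b$ is empty. If it is positive, then $h_a>0$ wherever $h_b\ge0$, and $a$ plays no part in (2.3). Thus 2.6, applied to the exact choice, shows that every nonempty $(F_J,\partial F_J)$ is a DC cone.

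Let $K$ be the nerve of the cover $\{V_b\}$. It is locally finite and has dimension at most $\nu$. Let $D_J$ be the dual cone of the simplex $J$ in the barycentric subdivision of $K$. It is the cone on $\partial D_J=\bigcup_{J'\supsetneq J}D_{J'}$. The sets $D_J-\partial D_J$ partition $|K|$, and the sets $F_J-\partial F_J$ partition $X$.

We construct compatible DC homeomorphisms $D_J\to F_J$ by downward induction on $|J|$. Those already constructed unite to a homeomorphism $\partial D_J\to\partial F_J$. Since $\partial F_J$ is DC homeomorphic to a polyhedron, this map and its inverse are DC by 2.1(1). It extends over the cones by 2.1(2).

The union of all these maps is a homeomorphism $|K|\to X$. It is DC in both directions by 2.1(1), applied in $|K|$ and in the charts of $X$. ∎

The next theorem contains (1.3). It does not assume that the inverse map is DC.

**Theorem 2.11** *Let $f:P\to P'$ be a locally bi-Lipschitz homeomorphism of polyhedra whose coordinates are DC. For every continuous $\varepsilon:P\to(0,\infty)$ there is a PL homeomorphism $g:P\to P'$ with $|g-f|<\varepsilon$.*

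**Proof** We may assume that $P\subset R^M$ and $X=P'\subset R^N$ are closed. Extend $f$ to a DC map on $R^M$ by a smooth partition of unity. By (H), its coordinates are differences of convex functions $u_j$ on $R^M$. Add $|z|^2$ to every $u_j$.

Repeat the construction of 2.10 with two families of charts at once, each family covering $X$. The first consists of restrictions of $f$, all using these $u_j$. The second consists of restrictions of the identity of $P'$, presented in the same way. We also require that $6r_l<\varepsilon\circ f^{-1}$ on $X\cap B(p,3r_l)$ whenever $p$ is good at level $l$. This gives one family of balls and one nerve $K$.

Let $\tilde u_j$ be the supremum of supporting affine functions of $u_j$ at the points of a fine locally finite subset of $R^M$. A supporting function at $z'$ is at most $u_j(z)-|z-z'|^2$ at $z$. So the supremum is locally a finite maximum, and $\tilde u_j$ is convex and PL. It can be made to approximate $u_j$ within any positive continuous function. Approximate $|x|^2$ by a convex PL function $Q$ in the same way.

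For each $b$ choose a chart of the first family with $p_b\in X_\beta$. We take the approximations so close that the PL functions (2.5) satisfy four conditions.

- For every $b$, the pair $(\tilde u,Q)$ is an $\eta_\beta$-approximation at $b$.
- For every $b$, we have $\varphi_b>0$ on $P-O_b$.
- If $a\ne b$ has $l_a\le l_b$ and is not a neighbor of $b$, then $\varphi_a$ has the same constant sign on $O_b$ as $\phi_a\circ f$.
- The sets $\{\varphi_b<0\}$ cover $P$.

This is possible because the family of balls is locally finite and the exact choice satisfies these conditions with strict inequalities.

Form the cells $\tilde F_J\subset P$ from these functions. By 2.6, the cell $\tilde F_J$ is nonempty exactly when $F_J$ is, and then $(\tilde F_J,\partial\tilde F_J)$ is a PL cone. The induction in 2.10, now with PL coning, gives a PL homeomorphism $|K|\to P$. It carries $D_{\{b\}}$ into $f^{-1}B(p_b,3r_b)$.

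The same argument with the second family gives a PL homeomorphism $|K|\to P'$ carrying $D_{\{b\}}$ into $B(p_b,3r_b)$. The composite $P\to|K|\to P'$ is the required map $g$. ∎

## 3 Equivalent formulations of triangulability

Manifolds are assumed Hausdorff and second countable. A *DC surface* is a closed subset of $R^N$ which is locally the graph of a DC map over an open subset of a coordinate subspace.

**Theorem 3.1** *In every dimension, each DC manifold is DC homeomorphic to a PL manifold, and this PL manifold is unique up to PL homeomorphism. Consequently the following statements are equivalent for a topological manifold $M^n$.*

1. *$M$ has a combinatorial triangulation.*
2. *$M$ has an atlas whose transition maps are locally finite composites of PL homeomorphisms and $C^2$ diffeomorphisms.*
3. *$M$ has a DC atlas.*
4. *$M$ is homeomorphic to a DC surface.*

**Proof** $(1)\Rightarrow(2)\Rightarrow(3)$ The first implication is immediate, and the second follows from (H).

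$(3)\Rightarrow(4)$ Since $M$ has covering dimension $n$, it is covered by $n+1$ DC charts $\kappa_0,\dots,\kappa_n$ with possibly disconnected domains. Locally finite sums of bump functions give a proper DC function $\chi$. They also give DC functions $\chi_i$, supported in the domain of $\kappa_i$, such that the interiors of the sets $\{\chi_i=1\}$ cover $M$.

The map $(\chi,\chi_i,\chi_i\kappa_i)_i$ is a closed embedding. Where $\chi_i=1$, the chart $\kappa_i$ is a coordinate projection of the image. So the image is a DC surface, and it is DC homeomorphic to $M$.

$(4)\Rightarrow(1)$ A DC surface is a DC polyhedron, so it is DC homeomorphic to some $|K|$ by 2.10. Every point of $|K|$ then has an open neighborhood DC homeomorphic to an open subset of $R^n$. By 2.11 that neighborhood is PL homeomorphic to the same open subset. Thus $K$ is a combinatorial manifold.

The last two implications prove the existence assertion. Uniqueness follows from 2.11. ∎

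For $n\ge5$, Theorem 3.1 and [KS] show that $M^n$ has a DC atlas exactly when $KS(M)=0$. In view of [Su], each dimension $n\ge5$ therefore contains Lipschitz manifolds with no DC structure. For closed $M$, Theorem 2.10 likewise shows that (1.1) holds exactly when $M$ is homeomorphic to a DC polyhedron.

A Whitehead triangulation of a smooth manifold is a DC homeomorphism by 2.1(1). PL manifolds of dimension at most 6 have unique smoothings. Hence the DC and smooth classifications agree in these dimensions. In particular, a 4-manifold has a DC atlas exactly when it is smoothable, and DC homeomorphic smooth 4-manifolds are diffeomorphic.

Convexity enters the proof of 2.6 through the convergence of derivatives in (2.8). The mere existence of derivatives cannot replace it. Call an open embedding $h$ between subsets of $R^n$ *smooth at the point $x$* if there is a germ of a $C^\infty$ diffeomorphism $g$ at $x$ with
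$$|h(y)-g(y)|=O(|y-x|^k)\quad\text{for every }k.$$
This property passes to composites and inverses at the corresponding points. It implies that $h$ has an invertible derivative at $x$. We have not seen the following consequence of [KS] recorded.

**Theorem 3.2** *Every closed topological manifold $M^n$ with $n\ge5$ has an atlas whose transition maps are smooth at each point in this sense. In particular, in every dimension $n\ge5$ there is a closed manifold with an everywhere differentiable atlas and no simplicial triangulation.*

**Proof** For $n\ge5$, all smooth structures on $R^n$ are concordant, and concordance implies isotopy with majorant control [KS, Essays I and IV]. This gives the following statement, whose prototype is due to Connell [Co].

**(3.3)** *Let $B\subset R^n$ be an open ball, $h:B\to R^n$ an open embedding, and $\varepsilon:B\to(0,\infty)$ continuous. There is a homeomorphism $e$ of $B$ with $|e(y)-y|<\varepsilon(y)$ such that $he$ is a $C^\infty$ embedding.*

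Suppose that an open set $\Omega\subset M$ already has an atlas of the required kind, and let $\kappa:U\to R^n$ be another topological chart. Put $Y=\Omega\cap U$. Cover $Y$ by coordinate balls $B_1,B_2,\dots$ of the given atlas, locally finite in $Y$. Choose them with compact closures in $Y$ and in their charts.

We construct homeomorphisms $e_j$ of $M$, equal to the identity outside $B_j$, and put $E_j=e_1\cdots e_j$. By (3.3) we can arrange that $\kappa E_j$ is a $C^\infty$ embedding on $B_j$. We can also arrange that, for $y\in B_j$,
$$|e_j(y)-y|\le \exp\bigl(-1/\operatorname{dist}(y,\partial B_j)\bigr),\qquad d(E_jy,E_{j-1}y)\le2^{-j}d(y,M-Y).$$
The first inequality is in the coordinates of $B_j$, and $d$ is a fixed metric on $M$.

The first inequality makes $e_j$ tangent to the identity to infinite order at each point of $\partial B_j$. So $\kappa E_j$ is smooth at every point of $B_j$, and also at every point where $\kappa E_{j-1}$ was smooth.

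The sequence $E_j$ is locally stationary on $Y$ and is the identity elsewhere. By the second inequality its limit $E$ is continuous. It is injective and preserves components, so it is a homeomorphism of the closed manifold $M$. It preserves $U$, and $\kappa E$ is smooth at every point of $Y$. Adding the chart $\kappa E$ extends the atlas over $\Omega\cup U$.

Finitely many such steps cover $M$. The last assertion follows by applying this to the manifolds of [Man]. ∎
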